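\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\CP}{\mathbf{CP}}
\newcommand{\dd}{\partial\bar{\partial}}
\newcommand{\p}{\partial}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mR}{\mathcal{R}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\title[Hyperplane arrangements]{Calabi-Yau metrics with cone singularities along hyperplane arrangements: all dimensions and all angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every klt weighted arrangement of hyperplanes through the origin of $\C^n$ carries a local Calabi-Yau metric with the corresponding cone angles. The tangent cone is a product of Calabi-Yau cones, one for each stable factor of the arrangement. The same cone arises from any conical K\"ahler-Einstein metric on a compact manifold at a point where the divisor has this form. We also prove the conjecture of de Borbon and Edwards on metrics with cone singularities along $\{x_1x_2=z^m\}\subset\C^3$, including the endpoint angle.
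\end{abstract}

\maketitle

\section{Introduction}

K\"ahler-Einstein metrics with cone angles along a divisor are well understood where the divisor has normal crossings \cite{Don,GP}. At other points, the first problem is to find the tangent cone. For lines through a point of $\C^2$, de Borbon and Spotti \cite{dBS} treated the stable range of angles, and de Borbon and Edwards \cite{dBE} constructed local Calabi-Yau metrics in the unstable range. The latter paper leaves the borderline angles open and ends with a conjecture in dimension three. Here we treat hyperplanes in every dimension, with all possible angles, and we prove that conjecture.

Let $W$ be the space of linear forms on $\C^n$, $n\geq2$. Take distinct hyperplanes $H_j=\{\ell_j=0\}$, with $\ell_j\in W$, and weights $a_j=1-\beta_j\in(0,1)$. For a nonzero subspace $U\subset W$ put
\[
a(U)=\sum_{\ell_j\in U}a_j,\qquad \mu(U)=\frac{a(U)}{\dim U}.
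\]
We call $\mu(U)$ the slope of $U$. A quotient of $W$ inherits the nonzero images of the $\ell_j$, with their weights. The function $\prod|\ell_j|^{-2a_j}$ is locally integrable exactly when
\begin{equation}\label{klt}
\mu(U)<1\quad\text{for all }0\neq U\subset W.
\end{equation}
This is the klt condition. It is necessary for the existence of a Calabi-Yau metric with bounded potential.

Construct a flag $0=U_0\subset U_1\subset\dots\subset U_s=W$ as follows: among the subspaces of $W/U_{k-1}$ of largest slope, let $E_k=U_k/U_{k-1}$ be one of least dimension. Set
\[
n_k=\dim E_k,\qquad \gamma_k=1-\mu(E_k).
\]
If $n_k=1$, let $\mC(E_k)$ be the flat cone $\C_{\gamma_k}$ of total angle $2\pi\gamma_k$. Otherwise $E_k$ defines a stable arrangement in $\CP^{n_k-1}$, and $\mC(E_k)$ is the Calabi-Yau cone over its conical K\"ahler-Einstein metric; see Section \ref{sect:models}. Our main result is the following.

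\begin{theorem}\label{thm:arr}
If \eqref{klt} holds, then a neighbourhood of $0\in\C^n$ carries a K\"ahler metric $\omega_{CY}$, with continuous potential, such that:
\begin{enumerate}
\item[(a)] its cone angle along $H_j\setminus\bigcup_{l\neq j}H_l$ is $2\pi\beta_j$;
\item[(b)] $\det(\omega_{CY})=\prod_j|\ell_j|^{2\beta_j-2}$;
\item[(c)] its tangent cone at $0$ is unique and isometric to
\[
\mC(E_1)\times\dots\times\mC(E_s).
\]
In particular, its volume density at $0$ is $\prod_k\gamma_k^{n_k}$.
\end{enumerate}
\end{theorem}

Cone angles are meant in Donaldson's sense \cite{Don}, and tangent cones are pointed Gromov-Hausdorff limits. If $n=2$ and $a_1>\sum_{j\geq2}a_j$, then $U_1=\C\ell_1$ and we recover the main theorem of \cite{dBE}. If equality holds, the same formula gives $\C_{\beta_1}\times\C_{\beta_1}$.

The method also applies to some divisors which are not arrangements.

\begin{theorem}\label{thm:cA}
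Let $n\geq3$, and let $g(z)$ be a polynomial on $\C^{n-2}$ which vanishes to order $m\geq3$ at $0$. Set $f=x_1x_2-g(z)$, and let $2/m\leq\beta<1$. Near $0\in\C^n$ there is a K\"ahler metric, with continuous potential and determinant $|f|^{2\beta-2}$, which has cone angle $2\pi\beta$ along the smooth part of $\{f=0\}$. Its tangent cone at $0$ is unique and isometric to $\C_\beta\times\C_\beta\times\C^{n-2}$.
\end{theorem}

The case $n=3$, $\beta>2/m$ is the conjecture of \cite[Section 6.2]{dBE}.

Both theorems follow from a statement about all solutions of the conical equation. Let $(X,\theta)$ be a compact K\"ahler manifold. Let $D=\sum a_jD_j$ be a klt divisor with real coefficients in $(0,1)$, and let $s_j$ be defining sections, measured in smooth Hermitian metrics. Consider $\omega=\theta+i\dd\varphi\geq0$, with $\varphi$ bounded, such that
\begin{equation}\label{MA}
\omega^n=e^{\psi_0-\lambda\varphi}\prod_j|s_j|^{-2a_j}\,\theta^n,\qquad \psi_0\in C^\infty(X),\quad\lambda\in\R.
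\end{equation}
This includes the K\"ahler-Einstein metrics of $(X,D)$, of any sign.

\begin{theorem}\label{thm:all}
Let $\omega$ solve \eqref{MA}. Suppose that, in holomorphic coordinates centred at $p\in X$, the divisor $D$ is either $\sum a_jH_j$ as in Theorem \ref{thm:arr}, or $(1-\beta)\{f=0\}$ as in Theorem \ref{thm:cA}. Then the tangent cone of $\omega$ at $p$ is unique, and it is the cone given in that theorem.
\end{theorem}

We comment on related work. Donaldson and Sun \cite{DS1,DS2} described the tangent cones of K\"ahler-Einstein limits by algebraic degenerations, which Li \cite{CLi} proposed to compute by minimizing normalized volume. Karmakar \cite{Kar} has extended their uniqueness theorem to conical log Fano pairs with rational angles, and compares the cone with the volume minimizing degeneration under an additional hypothesis. Fujita \cite{Fuj} characterized the K-stable projective arrangements, and de Borbon and Panov \cite{dBP} constructed flat cone metrics for special arrangements. Our proof computes the tangent cone directly, without gluing or normalized volumes. Unlike the construction in \cite{dBE}, it gives no rate of convergence.

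\subsection*{Outline}
Section \ref{sect:models} introduces the model cones. In Section \ref{sect:limits} we blow up the metric. Using the results of Liu and Sz\'ekelyhidi \cite{LS1,LS2}, we obtain an affine cone $Z$ with a conical Ricci-flat metric. The core of the paper is Section \ref{sect:slope}. There we prove a slope inequality on $Z$ and use it to show that suitably normalized \emph{linear} coordinates never degenerate, so that $Z\cong\C^n$. The inequality adapts the Kobayashi-L\"ubke argument for the polystability of Hermitian-Einstein bundles \cite{Kob}; see \cite{dB} for a version of that argument for cone metrics on compact manifolds. In Section \ref{sect:ident} we split $Z$ and identify its factors. Section \ref{sect:general} contains examples.

\section{Model cones}\label{sect:models}

An \emph{arrangement} is a vector space $E$ with finitely many nonzero vectors $\ell_j$, possibly proportional, and weights $a_j>0$. Isomorphisms are required to match the lines $\C\ell_j$. Note that $a(E)=a(U)+a(E/U)$. We call $E$ \emph{semistable} if $\mu(U)\leq\mu(E)$ for all $0\neq U\subsetneq E$, and \emph{stable} if these inequalities are strict. The $E_k$ above are stable. A semistable arrangement of positive slope is spanned by its $\ell_j$.

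We say that $E'$ is a \emph{limit} of $E$ if they have the same weights and there are linear isomorphisms $A_i:E\to E'$ with $\C A_i\ell_j\to\C\ell_j'$ for all $j$. The next two lemmas are standard arguments in slope stability.

\begin{lemma}\label{lem:limit}
Let $E'$ be a semistable limit of $E$. Then $E$ is semistable. If $\mu(U)=\mu(E)$ and $A_iU\to U'$, then $\ell_j'\in U'$ if and only if $\ell_j\in U$. If $E$ is stable, then $E'\cong E$.
\end{lemma}

\begin{proof}
Any limit point $U'$ of $A_iU$ contains the $\ell_j'$ with $\ell_j\in U$. So $\mu(U)\leq\mu(U')\leq\mu(E)$, which gives the first two claims. Let $A$ be a limit point of $A_i/\|A_i\|$. Then $A\ell_j\in\C\ell_j'$. If $E$ is stable and $\ker A\neq0$, then
\[
a(AE)\geq a(E)-a(\ker A)>\mu(E)\dim AE,
\]
contrary to the semistability of $E'$.
\end{proof}

\begin{lemma}\label{lem:HN}
Suppose that $W$ has an increasing filtration whose quotients are semistable with strictly decreasing slopes. Then the flag $U_k$ refines it, and each $E_k$ has the slope of the quotient in which it lies.
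\end{lemma}

\begin{proof}
Let $\mF$ be the first step. Intersecting a subspace $U$ with the filtration gives $\mu(U)\leq\mu(\mF)$, with equality only if $U\subset\mF$. Hence $U_1\subset\mF$, and $\mF/U_1$ is zero or semistable of the same slope. Continue with $W/U_1$.
\end{proof}

Let $E$ be stable of dimension $e$, with $\gamma=1-\mu(E)>0$. A \emph{cone potential} is a continuous plurisubharmonic function $\rho^2$ on $E^*$, positive away from $0$, such that
\[
\rho(ty)=|t|^\gamma\rho(y)\quad(t\in\C),\qquad (i\dd\rho^2)^e=c\prod|\ell_j|^{-2a_j}\,dV.
\]
We write $\mC(E)$ for the completion of the complement of the hyperplanes in the metric $\frac i2\dd\rho^2$. The existence of a cone potential will come out of the proof of Theorem \ref{thm:all}.

\begin{lemma}\label{lem:unique}
The cone potential is unique up to a constant factor, so $\mC(E)$ is unique up to isometry. Its volume density is $\gamma^e$.
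\end{lemma}

\begin{proof}
This is clear for $e=1$. For $e\geq2$, the current $\gamma^{-1}i\dd\log\rho^2$ descends to a K\"ahler-Einstein metric with continuous potential on $(\CP^{e-1},\sum a_j\{\ell_j=0\})$, in the Fubini-Study class. By Berndtsson's uniqueness theorem \cite{Ber}, two such metrics differ by the flow of a holomorphic vector field which preserves the divisor. Such a field comes from an endomorphism of $E$ having every $\ell_j$ as an eigenvector. The $\ell_j$ span $E$, so $a$ is additive over the eigenspaces, and stability forces the endomorphism to be scalar.

By Stokes' theorem, the ratio of the volume of $\{\rho<1\}$ to that of the Euclidean ball equals the ratio of the Monge-Amp\`ere masses of $\log\rho^2$ and $\log|y|^2$. This is $\gamma^e$.
\end{proof}

\section{Blow-up limits}\label{sect:limits}

Fix a solution $\omega$ of \eqref{MA}. It is known that $\varphi$ is H\"older continuous on $X$ \cite{Kol} and smooth off $D$ \cite{BBEGZ}. The letters $C$ and $c$ denote constants which may change from line to line.

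\subsection{The metric as a Ricci limit}
Let $Y$ be a non-collapsed limit of K\"ahler manifolds with Ricci curvature bounded below. We use freely the Cheeger-Colding theory \cite{CC}, the gradient estimate for harmonic functions, and potential theory on $Y$ \cite{BB}. We recall three facts.
\begin{itemize}
\item A closed set of zero capacity has zero measure. It is removable for subharmonic functions which are locally bounded above.
\item If $Y$ is a Riemannian manifold off such a set, then $Y$ is the completion of that manifold. Indeed, the truncated length distance from a point is a Sobolev function with gradient at most $1$, hence is $1$-Lipschitz \cite{AGS}.
\item If $h\not\equiv0$ is a locally uniform limit of holomorphic functions, then $h$ is harmonic and $\log|h|$ is subharmonic. So $\{h=0\}$ has zero capacity.
\end{itemize}
The following approximation is standard; see \cite{GSS} for much more general results.

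\begin{lemma}\label{lem:approx}
The completion of $(X\setminus D,\omega)$ is homeomorphic to $X$, and its distance satisfies $d\geq c\,d_\theta$. There are smooth K\"ahler metrics $\omega_\epsilon\in[\theta]$ with $\Ric(\omega_\epsilon)\geq-C\omega_\epsilon$ whose distance functions converge uniformly to $d$.
\end{lemma}

\begin{proof}
Fix $\kappa>|\lambda|$ and write $\omega^n=e^{\kappa\varphi-\psi}\theta^n$. Then $\psi$ is quasi-plurisubharmonic and $e^{-\psi}\in L^q$ for some $q>1$. In $\psi$, replace $|s_j|^2$ by $|s_j|^2+\epsilon$ and replace $\varphi$ by a Richberg regularization. This gives smooth functions $\psi_\epsilon$ with $i\dd\psi_\epsilon\geq-C\theta$, such that $\psi_\epsilon\to\psi$ smoothly off $D$ and $e^{-\psi_\epsilon}\to e^{-\psi}$ in $L^q$.

Solve $\omega_\epsilon^n=e^{\kappa\varphi_\epsilon-\psi_\epsilon}\theta^n$ for $\omega_\epsilon=\theta+i\dd\varphi_\epsilon$. By Ko\l odziej's estimates \cite{Kol}, the $\varphi_\epsilon$ are uniformly H\"older and converge to $\varphi$. We have $\Ric(\omega_\epsilon)\geq-\kappa\omega_\epsilon-C\theta$, so the Chern-Lu inequality gives $\omega_\epsilon\geq c\,\theta$. This proves the Ricci bound and, by Evans-Krylov theory, smooth convergence off $D$.

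A H\"older bound on the potential implies $d_\epsilon\leq Cd_\theta^\alpha$ for some $\alpha>0$ \cite[Theorem 4.1]{YLi}. Hence the $d_\epsilon$ subconverge uniformly to a distance on $X$ which induces its topology. The facts above identify this distance with $d$.
\end{proof}

\subsection{Behaviour along the divisor}
Call a limit space $Y$ \emph{admissible} if:
\begin{itemize}
\item it is also a normal complex space, whose holomorphic functions are locally limits of holomorphic functions on the approximating manifolds;
\item off a proper analytic subset it is a K\"ahler manifold, whose form $\omega$ has continuous local potentials on $Y$.
\end{itemize}
Thus $X$ is admissible.

\begin{lemma}\label{lem:conic}
Let $Y$ be admissible.
\begin{enumerate}
\item[(i)] Suppose that in a chart $(x,w_2,\dots,w_n)$ we have $\omega=i\dd u$, with $u$ smooth off $\{x=0\}$, and $\det(\omega)=e^{G-\lambda u}|x|^{-2a}$, with $G$ smooth and $a>0$. Then $a<1$, and $\omega$ is locally uniformly equivalent to the metric of $\C_{1-a}\times\C^{n-1}$.
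\item[(ii)] If $h\not\equiv0$ is holomorphic, then the Riesz measure $\Delta\log|h|$ is a dimensional multiple of $[\dv h]\wedge\omega^{n-1}$. It has no mass on analytic sets of codimension two.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The volume is finite, so $a<1$. The gradient estimate for the coordinates gives $\omega\geq c\,\omega_{\C^n}$. Let $T_t$ be translation by $t\in\C$ in the variable $w_k$, and put
\[
v_\tau=\tau^{-2}\Big(\frac1{2\pi}\int_0^{2\pi}T_{\tau e^{i\vartheta}}^*u\,d\vartheta-u\Big)\geq0.
\]
Off $\{x=0\}$ we have $\operatorname{tr}_\omega T_t^*\omega-n\geq\log(T_t^*\omega^n/\omega^n)$. Averaging gives $\Delta v_\tau\geq-C(1+v_\tau)$. As $v_\tau$ is bounded, this holds across $\{x=0\}$. Moving the difference quotient onto a cut-off function shows that $\int v_\tau|x|^{-2a}dV\leq C$ locally. The mean value inequality now gives $v_\tau\leq C$, independently of $\tau$.

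Thus $u_{w_k\bar w_k}\leq C$ for all $k$. Cramer's rule gives $|dx|_\omega\leq C|x|^a$, so $\omega$ dominates a multiple of the model metric. The two volume forms are comparable, and the reverse bound follows.

(ii) Let $v=\log(|h|^2+\delta)$. The current $\omega^{n-1}$ is closed and has no mass on proper analytic subsets. Integrating by parts against smooth test functions, we see that $\Delta v$ is a dimensional multiple of $i\dd v\wedge\omega^{n-1}$. Let $\delta\to0$. Since the potentials of $\omega$ are continuous, the product converges to $2\pi[\dv h]\wedge\omega^{n-1}$. This is the Monge-Amp\`ere measure of a bounded potential on the hypersurface, so it has no mass on proper analytic subsets of its components. See \cite{Dem} for these properties on complex spaces.
\end{proof}

By (i), near a smooth point of $D$ the metric $\omega$ is uniformly equivalent to the model. Chen and Wang \cite{CW} proved that such a solution has a $C^{2,\alpha,\beta}$ potential. Hence \emph{$\omega$ has standard cone singularities along the smooth part of $D$}.

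Near $p$ write $D=\sum a_j\{f_j=0\}$, where the $f_j$ are reduced and pairwise coprime. Let $B_r=B(p,r)$. For $r\leq r_0$, with $r_0$ small, set
\[
\|h\|_r^2=r^{-2n}\int_{B_r}|h|^2.
\]
We use the same notation on tangent cones.

\begin{lemma}\label{lem:doubling}
We have $\|f_j\|_{2r}\leq C\|f_j\|_r$ for all small $r$.
\end{lemma}

\begin{proof}
Let $\nu=\Delta\log|f_j|$. By Lemma \ref{lem:conic} and the cone structure, $\nu$ is a multiple of the Hausdorff measure $\mathcal H^{2n-2}$ on the smooth part of $\{f_j=0\}$. At smooth points of $D$ the volume density is at most $\max\beta_j<1$, so these points lie in a fixed quantitative stratum $S^{2n-2}_\epsilon$. Cheeger, Jiang and Naber \cite{CJN} proved that $\mathcal H^{2n-2}(S_\epsilon^{2n-2}\cap B_r)\leq Cr^{2n-2}$. Hence $\nu(B_r)\leq Cr^{2n-2}$.

For $r=2^{-k}r_0$, write $\log|f_j|=h_r-g_r$ on $B_r$, where $h_r$ is harmonic and $g_r\geq0$ is the Green potential of $\nu$. Then
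\[
\int_{B_r}g_r\leq Cr^2\nu(B_r)\leq Cr^{2n}.
\]
The harmonic function $h_{2r}-h_r=g_{2r}-g_r$ therefore has gradient at most $C/r$ on $B_{r/2}$. Summing over scales gives $|\nabla h_r|\leq C/r$ on $B_{r/2}$. So the supremum of $\log|f_j|$ on $B_{r/2}$ exceeds its average on $B_{r/16}$ by at most $C$. The lemma follows from Jensen's inequality.
\end{proof}

\subsection{The complex structure of a tangent cone}
Let $(Z,o)$ be the limit of $(X,r_i^{-1}d,p)$ for some $r_i\to0$, and let $\rho$ be the distance from $o$. We pass to subsequences without comment. Put $\omega_i=r_i^{-2}\omega$ and $\omega_i'=r_i^{-2}\omega_{\epsilon_i}$, with $\epsilon_i$ so small that both sequences have the limit $Z$. We need two results of Liu and Sz\'ekelyhidi, neither of which assumes a polarization.
\begin{itemize}
\item The almost regular set $\mR\subset Z$ is open and invariant under dilations. It is covered by limits of holomorphic charts on $X$, in which $\omega_i'$ has potentials converging uniformly to $\rho^2$. (We write K\"ahler forms here as $\frac i2\dd$ of their potentials.) The set $Z\setminus\mR$ has locally finite $(2n-2)$-dimensional Minkowski content, hence zero capacity. See \cite[Theorem 1.4]{LS1} and \cite[Section 3]{LS2}.
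\item With this complex structure on $\mR$, the cone $Z$ is a normal affine variety. In a suitable embedding, its dilations extend to a linear torus action \cite[Theorem 1]{LS2}.
\end{itemize}
A function is \emph{homogeneous of degree $\eta$} if dilation by $t$ multiplies it by $t^\eta$. The coordinate ring of $Z$ consists of the holomorphic functions of polynomial growth, which are finite sums of homogeneous ones. It is positively graded, so its units are constant.

The next proof is the construction of \cite{DS1} and \cite[Section 3]{LS1}, with a coordinate ball in place of a polarization.

\begin{lemma}\label{lem:lift}
Every holomorphic function on $Z$ is a locally uniform limit of holomorphic functions on $(X,\omega_i')$. Every smooth point of the variety $Z$ has a chart which is a limit of holomorphic charts on $X$.
\end{lemma}

\begin{proof}
Let $\Omega$ be a coordinate ball about $p$, and let $u_i$ be a potential for $\omega_i'$ on $\Omega$. Fix a large $R$ and a small $\delta$. Choose a Lipschitz function $\chi$, with compact support in $\mR$, such that
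\[
\int_Z\big(|\nabla\chi|^2+(1-\chi)^2\big)e^{-\rho^2}<\delta^2.
\]
Apply Dirichlet's approximation theorem to the transition constants on a finite cover of $\operatorname{supp}\chi$. We obtain $K$ such that every flat unitary line bundle on $\mR$ has a power $k\leq K$ with a section $\sigma$ satisfying $\big||\sigma|-1\big|+|\nabla\sigma|<\delta$ on $\operatorname{supp}\chi$.

Let $t_0=1/(KR^2)$. In each chart of $\mR$ there are holomorphic functions $e_i$ with $|e_i|^2e^{-t_0u_i}\to e^{-t_0\rho^2}$. Their ratios on overlaps converge to constants of modulus one, which define a flat bundle. Take $k$ and $\sigma$ for this bundle, and put $t=kt_0\leq R^{-2}$. Dilations are isotopic to the identity, so they preserve the bundle up to isomorphism. Pull back $\chi\sigma$ by the dilation $\sqrt t$, and transplant it to $\Omega$ using the frames $e_i^k$. For the metric $t\omega_i'$ and the weight $e^{-tu_i}$, the $\bar\p$ of the result has $L^2$ norm $O(\delta)$.

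H\"ormander's estimate on $\Omega$ corrects it to a holomorphic function $S_i$. By the gradient estimate for holomorphic sections, $P_i=|S_i|^2e^{-tu_i}$ is uniformly close to $e^{-t\rho^2}$ on the ball of radius $3t^{-1/2}$, if $\delta$ is small. Let $\Omega_i$ be the component of $\{P_i>e^{-2}\}$ containing $p$. It is Stein, and it lies between the balls of radii $R$ and $2t^{-1/2}$. On it, $-t^{-1}\log P_i$ is a uniformly bounded potential for $\omega_i'$.

Now let $h$ be holomorphic on $Z$. Cut it off near $Z\setminus\mR$ by a function of small energy, and transplant it to $\Omega_i$. H\"ormander's estimate with the bounded potential corrects it to a holomorphic function which is close to $h$ in $L^2$. By the gradient estimate, it is uniformly close on the ball of radius $R/2$. A diagonal argument proves the first claim.

Finally, let $h=(h_1,\dots,h_n)$ be coordinates at a smooth point, with lifts $h^{(i)}$. Restricted to a small ball, $h^{(i)}$ is proper over a fixed Euclidean ball. It is finite there, because $\Omega$ is Stein. Over $h(q)$, with $q\in\mR$, all preimages approach $q$, and $h^{(i)}$ is a chart near $q$. So the degree is one and $h^{(i)}$ is biholomorphic.
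\end{proof}

Conversely, a limit of holomorphic functions is continuous on $Z$ and holomorphic on $\mR$. It is holomorphic on $Z$, since $Z\setminus\mR$ has locally finite $\mathcal H^{2n-2}$ measure in the ambient Euclidean metric as well.

By Lemma \ref{lem:doubling}, the functions $f_{j,i}=f_j/\|f_j\|_{r_i}$ converge to holomorphic functions $F_j\not\equiv0$ of polynomial growth. Set
\[
D_Z=\sum a_j\dv F_j,\qquad Z^\circ=Z_{\mathrm{reg}}\setminus\operatorname{supp}D_Z.
\]

\begin{proposition}\label{prop:cone}
On $Z^\circ$ the metrics $\omega_i$ converge in $C^0_{\mathrm{loc}}$ to the smooth metric $\omega_Z=\frac i2\dd\rho^2$. In each chart of $Z_{\mathrm{reg}}$,
\begin{equation}\label{coneMA}
\det(\omega_Z)=e^{G}\prod|F_j|^{-2a_j},\qquad G\text{ pluriharmonic}.
\end{equation}
The space $Z$ is admissible, and each $F_j$ is homogeneous.
\end{proposition}

\begin{proof}
In the charts of Lemma \ref{lem:lift}, the gradient estimate gives $\omega_i\geq c\,\omega_{\C^n}$. Also
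\[
\det(\omega_i)=e^{G_i+o(1)}\prod|f_{j,i}|^{-2a_j},
\]
where $G_i$ is pluriharmonic and the error tends to zero in a H\"older norm. The volume bound gives a local bound on $\int e^{G_i}$, so $G_i$ is locally bounded above. At a point of $Z^\circ$ it is bounded below. Hence $G_i\to G$.

Off $D_Z$ we now have two-sided bounds on $\omega_i$. The Evans-Krylov estimate for H\"older data \cite{Wang} gives convergence to a solution of \eqref{coneMA}, which is smooth and Ricci-flat. On a cone $\Delta\rho^2=4n$ and $|\nabla\rho|=1$, so Bochner's formula shows that $\rho^2/2$ has Hessian equal to the metric. Thus $\rho^2$ is a continuous potential, and $Z$ is admissible.

Dilations multiply the volume form by constants, so they preserve $D_Z$ and each of its components. Hence they multiply $F_j$ by units, which are constants.
\end{proof}

\section{The slope inequality}\label{sect:slope}

\subsection{Homogeneous forms}
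All homogeneous functions in this subsection are holomorphic and nonconstant on $Z$.

\begin{proposition}\label{prop:slope}
Let $y_1,\dots,y_e$ be homogeneous, with $\sigma=dy_1\wedge\dots\wedge dy_e\not\equiv0$. Let $h_l$ be homogeneous functions and $b_l>0$ numbers such that $\sum b_l\dv h_l\leq D_Z$ and $dh_l\wedge\sigma=0$. Then
\begin{equation}\label{slope}
\sum_{k=1}^e(\deg y_k-1)\geq\sum_lb_l\deg h_l.
\end{equation}
If equality holds, then locally on $Z^\circ$ the form $\sigma\prod h_l^{-b_l}$ is parallel.
\end{proposition}

\begin{proof}
Put $A=\log|\sigma|$ and $B=\sum b_l\log|h_l|$. Since $\omega_Z$ is Ricci-flat, $A$ is subharmonic on $Z^\circ$. It is locally bounded above because the $y_k$ are locally Lipschitz. So it is subharmonic on $Z$.

Let $S$ be the union of the singular loci of $Z$ and of $\operatorname{supp}D_Z$. It has codimension at least two. We claim that $A-B$ is locally bounded above on $Z\setminus S$. Only points where some $h_l$ vanishes need attention. There we can choose a coordinate $x$ such that $h_l$ is a power of $x$ and $D_Z=a\{x=0\}$. Then $dx\wedge\sigma=0$, so $\sigma=dx\wedge\sigma'$ with $\sigma'$ holomorphic. Lemma \ref{lem:conic}(i) gives $|\sigma|\leq C|x|^a$, while $e^B\geq c|x|^a$. This proves the claim.

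As $B$ is pluriharmonic on $Z^\circ$, it follows that $\Delta A\geq\Delta B$ off $S$. On $S$ the measure $\Delta A$ is nonnegative, and $\Delta B$ vanishes by Lemma \ref{lem:conic}(ii). Therefore $\Delta(A-B)\geq0$ on $Z$.

Let $\delta$ be the left side of \eqref{slope} minus the right side. Then $A-B-\delta\log\rho$ is invariant under dilations. For a radial function $\chi\geq0$ supported in an annulus, we get
\[
0\leq\int_Z(A-B)\Delta\chi=(2n-2)\,\delta\int_Z\chi\rho^{-2}.
\]
So $\delta\geq0$. If $\delta=0$, then $A-B$ is harmonic and invariant under dilations on $Z\setminus\{o\}$, hence constant. On a Ricci-flat K\"ahler manifold, a holomorphic form of constant norm is parallel.
\end{proof}

In particular, homogeneous functions have degree at least $1$, and those of degree $1$ have parallel differentials. Set
\[
J=n+\sum a_j\deg F_j.
\]
If a space $V$ has a basis of homogeneous functions, let $\deg V$ be the sum of their degrees.

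\begin{corollary}\label{cor:nondeg}
Let $V$ have a basis of $n$ homogeneous functions, and suppose that each $F_j$ is a polynomial in elements of $V$. Then $\deg V\geq J$. If equality holds, the differentials of a basis are generically independent.
\end{corollary}

\begin{proof}
The basis elements of degree $1$ have independent differentials, since these are parallel. Extend them to a maximal subset $y_1,\dots,y_e$ of the basis with generically independent differentials. Then $dF_j\wedge dy_1\wedge\dots\wedge dy_e=0$ for all $j$. By \eqref{slope},
\[
\deg V\geq J+\sum_{k>e}(\deg y_k-1).
\]
Every term of the last sum is positive.
\end{proof}

\subsection{Main estimate}
Let $W$ be the space of linear forms in the given coordinates $z_1,\dots,z_n$ at $p$. Consider the following hypothesis.
\begin{itemize}
\item[(H)] Whenever orthonormal bases of $(W,\|\cdot\|_{r_i})$ converge on a tangent cone $Z$ to a basis of a space $W_Z$, each $F_j$ is a polynomial in homogeneous elements of $W_Z$.
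\end{itemize}
Let $e^{2L(r)}$ be the Gram determinant of $z_1,\dots,z_n$ for the norm $\|\cdot\|_r$, and define
\[
Q(r)=n\log r+\sum a_j\log\|f_j\|_r-L(r).
\]
If $y_{1,i},\dots,y_{n,i}$ is an orthonormal basis at scale $r_i$, then \eqref{MA} gives, on bounded sets of $(X,\omega_i)$,
\begin{equation}\label{jac}
|dy_{1,i}\wedge\dots\wedge dy_{n,i}|_{\omega_i}=(c+o(1))\,e^{Q(r_i)}\prod|f_{j,i}|^{a_j},\qquad c>0.
\end{equation}
Evaluating near a point of $Z^\circ\cap\{\rho<1/2\}$ and using the gradient estimate, we see that $Q$ is bounded above. A lower bound expresses the non-degeneracy of the linear coordinates.

\begin{proposition}\label{prop:main}
Assume \emph{(H)}. Then $Q$ is bounded. For every sequence $r_i\to0$, orthonormal bases of $W$ subconverge to a basis of a space $W_Z$. This space is spanned by homogeneous functions, $\deg W_Z=J$, and any basis of it defines an isomorphism $Z\to\C^n$.
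\end{proposition}

\begin{proof}
Suppose first that the sequence satisfies
\begin{equation}\label{slow}
Q(r)\geq Q(r_i)-C\quad\text{for all } r\in[r_i,r_0].
\end{equation}
For fixed $R\geq1$ it follows that
\begin{equation}\label{growth}
\limsup_i\big(L(Rr_i)-L(r_i)\big)\leq J\log R+C.
\end{equation}
The eigenvalues of $\|\cdot\|^2_{Rr_i}$ relative to $\|\cdot\|^2_{r_i}$ are at least $R^{-2n}$. By \eqref{growth} they are also at most a power of $R$, up to a constant. So the $y_{k,i}$ converge to linearly independent functions $y_k$ of polynomial growth, which vanish at $o$.

Decompose $y_1\wedge\dots\wedge y_n=\sum_\eta\Lambda_\eta$ by degree, in the exterior power of the coordinate ring. Homogeneous functions of different degrees are orthogonal on balls. Hence the Gram determinant of the $y_k$ at radius $R$ is $\sum_\eta R^{2\eta}\|\Lambda_\eta\|_1^2$. By \eqref{growth}, only degrees $\eta\leq J$ occur.

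The lowest degree which occurs is $\deg V$, where $V$ is the $n$-dimensional space spanned by the lowest order terms of elements of $W_Z$. It contains the homogeneous elements of $W_Z$. By (H) and Corollary \ref{cor:nondeg}, $\deg V\geq J$. So only the degree $J$ occurs. Therefore $W_Z=V$, and $dy_1\wedge\dots\wedge dy_n\not\equiv0$. By \eqref{jac}, $Q(r_i)$ converges to a finite limit.

Let $\Phi=(y_1,\dots,y_n)$. Comparing the limit of \eqref{jac} with \eqref{coneMA}, we see that the Jacobian of $\Phi$ vanishes nowhere on $Z_{\mathrm{reg}}$. Since $\Phi$ is a limit of injective maps, it is injective on $Z_{\mathrm{reg}}$ by Hurwitz's theorem. So $\Phi$ is birational, and any regular function on $Z$ can be written as $P(y)/P'(y)$ with coprime polynomials $P,P'$.

If $P'$ is not constant, then $P'(y)$ is not a unit. It vanishes along a divisor of $Z$, and so does $P(y)$. This divisor meets $Z_{\mathrm{reg}}$, where $\Phi$ is a local biholomorphism. Then $\{P=P'=0\}$ contains a hypersurface, which is impossible. Hence the coordinate ring of $Z$ is $\C[y_1,\dots,y_n]$, and $\Phi$ is an isomorphism.

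It remains to remove the assumption \eqref{slow}. Suppose that $Q$ is not bounded below. As $Q$ is continuous, there are $r_i\to0$ with $Q(r_i)=\min_{[r_i,r_0]}Q\to-\infty$. This sequence satisfies \eqref{slow}, and we have just shown that $Q(r_i)$ then has a finite limit point. This contradiction proves that $Q$ is bounded. Consequently every sequence satisfies \eqref{slow}.
\end{proof}

\section{Identification of the tangent cone}\label{sect:ident}

\subsection{Splitting}
Assume (H), so that $Z=\C^n$ and $W_Z=\bigoplus_{\eta\geq1}W_\eta$ is graded by degree. Write $W_{\geq\eta}$ for the sum of the pieces of degree at least $\eta$. Suppose that each $F_j$ is a product of homogeneous elements of $W_Z$. Giving each factor $h_l$ of $F_j$ the weight $b_l=a_j$ makes $W_Z$ an arrangement.

\begin{lemma}\label{lem:split}
Each nonzero $W_\eta$ is semistable of slope $1-1/\eta$. Let $0=U_0'\subset\dots\subset U_s'=W_Z$ be a flag which refines the filtration $W_{\geq\eta}$. Suppose that each $E_k'=U_k'/U_{k-1}'$ is stable, with the slope of the $W_\eta$ in which it lies. Then each $E'_k$ has a cone potential, and $Z$ is isometric to $\prod\mC(E_k')$.
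\end{lemma}

\begin{proof}
For $U\subset W_\eta$, Proposition \ref{prop:slope} gives $(\eta-1)\dim U\geq\eta\,a(U)$. Take $U=W_\eta$ and sum over $\eta$. The result is $\deg W_Z-n\geq J-n$, which is an equality. This proves the first claim.

Each $U_k'$ is graded and gives equality in \eqref{slope}. So the differentials of its elements span a parallel subbundle of the holomorphic cotangent bundle of $Z^\circ$. The orthogonal projection $\Pi_k$ onto it is parallel, hence holomorphic.

Take a homogeneous basis of $W_Z$ adapted to the flag. In the frame of its differentials, the entries of $\Pi_k$ are $O(|x|^{-a})$ near a smooth point of $D_Z=a\{x=0\}$, by Lemma \ref{lem:conic}(i). Since $a<1$, they extend holomorphically to $\C^n$. The coefficient of $dy$ in $\Pi_k\,dy'$ is homogeneous of degree $\deg y'-\deg y$. For basis elements $y\in U_k'$ and $y'\notin U_k'$ this degree is at most zero. So the coefficient is constant, and it vanishes unless $\deg y=\deg y'$.

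We can therefore realize each $E_k'$ as a subspace of its $W_\eta$, in such a way that $W_Z=\bigoplus E_k'$ and the differentials of different summands are orthogonal. Then $\omega_Z=\sum\omega_k$ is block diagonal. Since it is closed, $\omega_k$ depends locally only on the variables in $E_k'$. Thus $\log\det\omega_Z$ is locally a sum of functions of separate groups of variables.

Let $v,v'$ be constant vectors in different factors. By \eqref{coneMA}, the function $\sum b_lh_l(v)h_l(v')/h_l^2$ extends holomorphically to $\C^n$. Proportional $h_l$ contribute positive multiples of the same term, so $h_l(v)h_l(v')=0$. Hence each $h_l$ lies in a single $E_k'$, and $Z^\circ$ is a Riemannian product.

The vector field $\rho\nabla\rho$ generates the dilations. It is the sum over $k$ of $\eta$ times the real Euler field of the $k$-th factor. If $\rho_k$ is the length of the $k$-th summand, then $\rho^2=\sum\rho_k^2$, and $\rho_k^2$ extends continuously as the restriction of $\rho^2$ to that factor. Its gradient is a multiple of the Euler field, so $\rho_k$ is invariant under scalar rotations. Thus $\rho_k(ty)=|t|^{1/\eta}\rho_k(y)$. Its Monge-Amp\`ere density is $\prod_{h_l\in E_k'}|h_l|^{-2b_l}$ times the exponential of a pluriharmonic function, which is constant by homogeneity. So $\rho_k^2$ is a cone potential. Taking completions finishes the proof.
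\end{proof}

\subsection{Hyperplane arrangements}
We prove Theorem \ref{thm:all} for $f_j=\ell_j$. Each $F_j$ belongs to $W_Z$ and is homogeneous, so (H) holds.

By Lemma \ref{lem:split}, $\deg F_j$ is greater than $1$ and lies in a finite set determined by $n$ and the weights. The continuous function $\log_2(\|\ell_j\|_{2r}/\|\ell_j\|_r)$ has all its limit points in this set as $r\to0$, so it converges. Thus $\eta_j=\deg F_j$ is independent of the tangent cone. Since $Q$ is bounded,
\begin{equation}\label{rates}
\|\ell_j\|_r=r^{\eta_j+o(1)},\qquad e^{L(r)}=r^{J+o(1)}.
\end{equation}
Define $\mF_1=W$, and $\mF_\eta=\operatorname{span}\{\ell_j:\eta_j\geq\eta\}$ for $\eta>1$. Fix a tangent cone. Let $A_i:W\to W_Z$ send the orthonormal basis at scale $r_i$ to its limit, so that $\C A_i\ell_j\to\C F_j$.

For $\eta>1$, the $F_j$ with $\eta_j\geq\eta$ span $W_{\geq\eta}$. Hence $\dim\mF_\eta\geq\dim W_{\geq\eta}$. On the other hand, choose a basis of $W$ adapted to $\mF$, using the $\ell_j$ in the steps with $\eta>1$. Every linear form has $\|\ell\|_r\leq Cr$. Hadamard's inequality and \eqref{rates} give
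\[
n+\int_1^\infty\dim\mF_\eta\,d\eta\ \leq\ J\ =\ n+\int_1^\infty\dim W_{\geq\eta}\,d\eta.
\]
So the dimensions agree for every $\eta$, and $A_i\mF_\eta\to W_{\geq\eta}$. After composing $A_i$ with maps tending to the identity, we may assume that $A_i\mF_\eta=W_{\geq\eta}$.

Since $F_j\notin W_{>\eta_j}$, we have $\ell_j\notin\mF_{>\eta_j}$. Therefore $W_\eta$ is a limit of the arrangement $\mF_\eta/\mF_{>\eta}$. By Lemma \ref{lem:limit}, the latter is semistable of slope $1-1/\eta$. By Lemma \ref{lem:HN}, the flag $U_k$ refines $\mF$.

Let $U_k'=\lim A_iU_k$. By Lemma \ref{lem:limit}, $U_k'$ contains exactly those $F_j$ with $\ell_j\in U_k$. So $E_k'=U_k'/U_{k-1}'$ is a limit of $E_k$. It is semistable, being a quotient of two subspaces of maximal slope in $W_\eta$. As $E_k$ is stable, $E_k'\cong E_k$. Lemma \ref{lem:split} now gives $Z\cong\prod\mC(E_k)$. By Lemma \ref{lem:unique}, this space does not depend on the sequence $r_i$. \qed

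\subsection{The hypersurfaces $x_1x_2=g(z)$}
Now let $D=(1-\beta)\{f=0\}$, with $f=x_1x_2-g(z)$. Write $F$ for the limit of $f/\|f\|_{r_i}$.

\begin{lemma}\label{lem:lower}
We have $\|f\|_r\geq c\,r^{2/\beta}$, and hence $\|f\|_r\geq c\,r^m$, for some $c>0$.
\end{lemma}

\begin{proof}
Suppose that $r_i^{-2}\|f\|_{r_i}^\beta\to0$. Let $Y=x_1\p_{x_1}-x_2\p_{x_2}$ and $dz=dz_1\wedge\dots\wedge dz_{n-2}$. The contraction of $Y$ with $dx_1\wedge dx_2\wedge dz$ is $df\wedge dz$. By \eqref{MA} and the bound $\omega\geq c\,\theta$, we get $|Y|_\omega\leq C|f|^{\beta-1}|df|_\omega$. In a relatively compact chart of $Z^\circ$ this gives
\[
|Y|_{\omega_i}\leq Cr_i^{-2}\|f\|_{r_i}^\beta\to0.
\]
As $Y$ is holomorphic, it tends to zero in $C^1$ in a smaller chart. So the orbits of the rotation $(e^{it}x_1,e^{-it}x_2,z)$ which start near the centre stay in the chart. By Wirtinger's inequality, a $2\pi$-periodic orbit of a vector field with Lipschitz constant less than $1$ is constant (compare \cite{Yorke}). Then the rotation fixes an open set, which is absurd.
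\end{proof}

We check (H). Let $\xi_k=\lim x_k/\|x_k\|_{r_i}$ and $\zeta_l=\lim z_l/r_i$. These belong to $W_Z$, and $\xi_k\neq0$. Since $|\zeta_l|\leq C\rho$, each $\zeta_l$ is zero or homogeneous of degree $1$. By Lemma \ref{lem:lower}, $c_2=\lim r_i^m/\|f\|_{r_i}$ is finite. If $g_m$ is the leading term of $g$, then
\[
F=c_1\xi_1\xi_2-P,\qquad P=c_2\,g_m(\zeta),
\]
for some constant $c_1$. If $c_2\neq0$, Lemma \ref{lem:lower} gives $\|F\|_R\geq cR^m$ for all $R>0$, and so $\deg F=m$. In either case $c_1\xi_1\xi_2$ is homogeneous. If $c_1\neq0$, then so are $\xi_1$ and $\xi_2$. This proves (H), and hence $Z=\C^n$.

We claim that $P=0$. Suppose not. The differentials of the functions in $W_1$ are parallel, so there is a parallel holomorphic vector field $V$ on $Z^\circ$ such that the $V\zeta_l$ are constants with $g_m(V\zeta)\neq0$. The components of $V$ are locally bounded, so it extends to $\C^n$. It preserves the volume form, and hence its local flow preserves $\dv F$.

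Now $F$ and $dF$ vanish at the origin, so they vanish along the trajectory of $V$ through the origin. At small nonzero times on this trajectory we have $c_1\xi_1\xi_2=P\neq0$. Since $\deg\xi_1+\deg\xi_2=m>2$, we may assume that $\eta=\deg\xi_2>1$. Apply to $F$ the linear vector field which acts as the identity on $W_\eta$ and as zero on the other graded pieces. The result is $c_1\xi_1\xi_2$ or $2c_1\xi_1\xi_2$, which is nonzero at these points. This contradicts $dF=0$, and proves the claim.

Thus $F=c_1\xi_1\xi_2$, and Lemma \ref{lem:split} applies. If $\xi_1$ and $\xi_2$ are proportional, they have degree $1/(2\beta-1)>1/\beta$. Otherwise both have degree $1/\beta$. As in the derivation of \eqref{rates}, the same alternative holds for all tangent cones, and $\|f\|_r=r^{\deg F+o(1)}$. Lemma \ref{lem:lower} rules out the first alternative. So $W_Z=\C\xi_1\oplus\C\xi_2\oplus W_1$, and Lemma \ref{lem:split} gives $Z\cong\C_\beta\times\C_\beta\times\C^{n-2}$. This completes the proof of Theorem \ref{thm:all}. \qed

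\subsection{Existence}
To prove Theorems \ref{thm:arr} and \ref{thm:cA}, we compactify. For an arrangement take $X=\CP^n$. The closure of the divisor is klt, since near every point it is a subarrangement of the given one.

For $f=x_1x_2-g(z)$, regard $g$ as a section of $\mathcal O(N)$ on $\CP^{n-2}$. Let $X$ be the fibrewise projective closure of $\mathcal O(N)\oplus\mathcal O$, with fibre coordinates $x_1,x_2$. The closure of $\{x_1x_2=g\}$ is smooth where it meets the lines at infinity. Elsewhere the pair is klt, because $|x_1x_2-t|^{2\beta-2}$ is locally integrable on $\C^2$, uniformly in $t$.

In both cases take $\lambda=0$. Choose $\psi_0$ so that the right side of \eqref{MA} is the desired volume form near the origin and has total mass $\int\theta^n$. Ko\l odziej's theorem \cite{Kol} gives a continuous solution. It has the stated cone angles by the discussion after Lemma \ref{lem:conic}. Its tangent cone is given by Theorem \ref{thm:all}, and the density formula follows from Lemma \ref{lem:unique}. \qed

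\section{General Picture}\label{sect:general}

\subsection{Stability}
By Lemma \ref{lem:HN} and the proof above, the flag $U_k$ refines the Harder-Narasimhan filtration of the arrangement, and the $E_k$ are the Jordan-H\"older factors of its quotients. These two stages mirror the two-step degeneration of \cite{DS2}. The metric detects the first stage through vanishing orders: by \eqref{rates}, a form $\ell_j\in U_k\setminus U_{k-1}$ has size $r^{1/\gamma_k+o(1)}$ on $B_r$.

As an example, take four planes in general position in $\C^3$, with weights $a_1\geq a_2\geq a_3\geq a_4$. There are three cases.
\begin{itemize}
\item If $2a_1<a_2+a_3+a_4$, the arrangement is stable and the tangent cone is $\mC(W)$.
\item If $2a_1\geq a_2+a_3+a_4$ and $a_2<a_3+a_4$, the tangent cone is the product of $\C_{\beta_1}$ with the flat cone on $\C^2$ which has angles $2\pi\beta_2,2\pi\beta_3,2\pi\beta_4$ along three lines.
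\item If $a_2\geq a_3+a_4$, the tangent cone is $\C_{\beta_1}\times\C_{\beta_2}\times\C_{\beta_3+\beta_4-1}$.
\end{itemize}

\subsection{Branched covers}
The example explains the threshold $2/m$ in Theorem \ref{thm:cA}. Give the planes $\{t_1=0\}$, $\{t_2=0\}$, $\{t_3=0\}$ and $\{t_1+t_2=t_3\}$ the weights $1/2$, $1/2$, $1-1/m$ and $1-\beta$. As was done for cusps in \cite{dBE}, pull back $\omega_{CY}$ by a branched cover, here $(u_1,u_2,z)\mapsto(u_1^2,u_2^2,z^m)$. For every $\beta\in(0,1)$ we get a Calabi-Yau metric with continuous potential whose determinant is a multiple of $|u_1^2+u_2^2-z^m|^{2\beta-2}$.

Balls about the origin pull back to balls, and their volumes are multiplied by $4m$. So the volume density of this metric at the origin is
\[
\begin{cases}
\beta/m&\text{if }0<\beta\leq 1/(2m),\\[2pt]
4(1+m\beta)^3/(27m^2)&\text{if }1/(2m)<\beta<2/m,\\[2pt]
\beta^2&\text{if }2/m\leq\beta<1.
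\end{cases}
\]
In the first two ranges it is larger than $\beta^2$. The tangent cone of this metric is therefore not $\C_\beta\times\C_\beta\times\C$ for any $\beta<2/m$.

\end{document}
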